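# Tracy–Widom fluctuations of the spectral gap of random regular graphs of every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tikhomirov and Youssef proved that the nontrivial eigenvalues of a uniformly random $d$-regular graph, ordinary or bipartite, are $O(\sqrt d)$ when $n^a\le d\le n/2$. We determine the limiting law of the extreme eigenvalues in both models whenever the graph and its complement have degree at least 3. We also prove a tail bound on the optimal scale and find the asymptotic proportion of Ramanujan graphs for all these degrees.

## 1. Introduction

Let $G$ be a uniformly random $d$-regular spanning subgraph of a host graph $\mathsf K$. In the *ordinary model*, $\mathsf K=K_n$ and $nd$ is even. In the *bipartite model*, $\mathsf K=K_{n,n}$. The *nontrivial* eigenvalues $\lambda_2\ge\lambda_3\ge\cdots$ of the adjacency matrix $A$ are those left after removing one copy of $d$ and, in the bipartite model, one copy of $-d$. Let $\lambda(G)$ be their largest absolute value. In the bipartite model, $\lambda(G)$ is the second singular value of a uniform $d$-regular digraph with loops allowed.

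### Previous results

Theorems A and B of Tikhomirov and Youssef [TY] state that in both models $\lambda(G)\le C(a,m)\sqrt d$ with probability at least $1-n^{-m}$, for $n^a\le d\le n/2$.

In the ordinary model, the first-order asymptotics of $\lambda(G)$ are known for fixed $d$ [F, Bo]. Vu's conjecture for growing $d$ has also been proved [BHKY, Sa, He]; see also [IM+]. Tracy–Widom fluctuations, and relative error bounds $n^{-2/3+\varepsilon}$, are known in three ranges:

* fixed $d\ge3$, by Huang, McKenzie and Yau [HMY], with a simplification in [BH];
* $n^\varepsilon\le d\le n^{1/3-\varepsilon}$, by Huang and Yau [HY], extending [BHKY];
* $n^{2/3+\varepsilon}\le d\le n/2$, by He [He].

He conjectured a Tracy–Widom law for all $3\le d\le n-4$, and that $d\approx n^{1/3}$ is the threshold above which almost all regular graphs are Ramanujan [He, Conjectures 1.5 and 1.6].

In the bipartite model, the best results I know are $\lambda(G)\le2\sqrt{d-1}+o(1)$ for fixed $d$ [BDH], and $\lambda(G)=O(\sqrt d)$ for all $d\le n/2$ [TY, Z].

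### New results

Let $\mathsf K$ have $\bar n$ vertices and degree $N+1$, and let $\iota$ indicate the ordinary model. Thus $(\bar n,N,\iota)$ is $(n,n-2,1)$ or $(2n,n-1,0)$. Assume throughout that $d_*=\min(d,N+1-d)\ge3$, and put

$$p=\frac{d-1}{N-1},\quad \sigma=\sqrt{Np(1-p)},\quad \mathcal A=\frac{d_*(d_*-1)}{(d_*-2)^2},\quad K=(\mathcal A\bar n)^{1/3},\quad \xi_i=\frac{\lambda_i+\iota p}{\sigma}.$$

Let $\Xi_n^\pm=\sum_i\delta_{K^2(\pm\xi_i-2)}$, summed over the nontrivial eigenvalues. Point processes converge in the vague topology of $(-\infty,\infty]$, which gives joint convergence of any fixed number of top points. Let $F_1$ be the GOE Tracy–Widom distribution function.

**Theorem 1.** Let $d=d(n)$ be any sequence with $d_*\ge3$. In the ordinary model, $(\Xi_n^+,\Xi_n^-)$ converges in law to two independent $\mathrm{Airy}_1$ point processes. In the bipartite model, $\Xi_n^+=\Xi_n^-$ converges to the $\mathrm{Airy}_1$ point process. In particular, in both models,

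$$\mathbb P\Big(K^2\Big(\frac{\lambda_2+\iota p}{\sigma}-2\Big)\le x\Big)\to F_1(x).$$

**Theorem 2.** There are absolute constants $C,c>0$ such that in both models, for large $n$, all $d$ with $d_*\geq3$, and $1\le x\le n^{1/10}$,

$$\mathbb P\big(\max_i|\xi_i|>2+xn^{-2/3}\big)\le Ce^{-cx^{3/5}}+n^{-1/11}.$$

For fixed $a,m>0$ and $d_*\ge n^a$, the last term can be replaced by $n^{-m}$, with constants depending on $a,m$.

So under the hypotheses of [TY, Theorems A and B], and with the same probability,

$$\lambda(G)\le(2+n^{-2/3}\log^2n)\,\sigma+\iota p .$$

**Corollary 3.** Uniformly in $d$, the probability that $\lambda(G)\le2\sqrt{d-1}$ is $F_1(dn^{-1/3})^2+o(1)$ in the ordinary model, and $F_1(2^{2/3}dn^{-1/3})+o(1)$ in the bipartite model.

In the ordinary model, Theorem 1 closes the two remaining gaps, $1\ll d\le n^{o(1)}$ and $n^{1/3-o(1)}\le d\le n^{2/3+o(1)}$. It proves He's Conjecture 1.5, with the scale corrected by the factor $\mathcal A$ that [HMY] found for fixed $d$. Corollary 3 confirms the conjectured Ramanujan threshold and gives its profile. The bipartite statements are, to my knowledge, new for every degree. Irregular degree sequences, treated in [TY, Theorem C], are not considered here.

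### Method and inputs

We count non-backtracking walks of length about $n^{1/3}$, following Feldheim and Sodin [FS]. Discarding tangled walks is an idea of Friedman [F] and Bordenave [Bo]. Centred non-backtracking operators appear in [BBK], and products of centred edge variables of regular graphs were estimated in [Sa]. Switching identities, which go back to McKay, are combined with row sums in [BHKY, He].

Three ingredients make the count work for every degree:

* a maximum principle for edges traversed once (Lemma 6);
* a truncation that involves only repeatedly traversed edges (Section 5);
* a permanent bound for the repeated traversals (Proposition 9).

We use three external results.

**(E1)** ([So]; see [FS, Part I].) Let $\mu_i$ be the eigenvalues of a symmetric $n\times n$ matrix with zero diagonal and independent uniform signs above it. Then $\sum_i\delta_{n^{2/3}(\mu_i/\sqrt n-2)}$ converges to the $\mathrm{Airy}_1$ point process.

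**(E2)** (See [AGZ, Chapter 3].) This process is Pfaffian with a polynomially bounded kernel. Its top point has law $F_1$, and $1-F_1(x)\le Ce^{-cx^{3/2}}$ for $x\geq0$. By Hadamard's inequality, its local counts have exponential moments, so it is determined by its moment measures. Also, each moment of its count in $[x,x+1]$ grows at most polynomially as $x\to-\infty$ and decays superexponentially as $x\to+\infty$.

**(E3)** (Weighted Ihara–Bass formula [WF].) Given symmetric weights $H_{uv}$ on the edges of a graph, define $B$ on directed edges by $B_{uv,xy}=H_{xy}\mathbf 1\{x=v,\ y\ne u\}$. Then

$$\det(1-zB)=\det\mathcal M(z)\prod_e(1-z^2H_e^2),$$

$$\mathcal M_{uv}=\frac{-zH_{uv}}{1-z^2H_{uv}^2}\quad(u\neq v),\qquad \mathcal M_{uu}=1+\sum_v\frac{z^2H_{uv}^2}{1-z^2H_{uv}^2}.$$

## 2. Local probabilities

Complementation in $\mathsf K$ replaces each $\xi_i$ by $-\xi_i$. We may therefore assume $d=d_*$, so that $p\le1/2$. Throughout, $n$ is large and estimates are uniform in $d$.

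Edges of $\mathsf K$ are called *pairs*, and a set of pairs is identified with the graph it spans. The *rank* of a graph is its number of edges, minus its number of vertices, plus its number of components.

Put $q=d-1$ and $q'=N-1-q$. For a pair $e$, let $H_e=(A_e-p)/\sigma$. It takes the values $\alpha=\sqrt{q'/(Nq)}\le q^{-1/2}$ and $\beta=-\sqrt{q/(Nq')}\ge-N^{-1/2}$. With $t=\alpha+\beta\in[0,1]$,

$$\alpha\beta=-\frac1N,\qquad H_e^2=tH_e+\frac1N,\qquad \sum_vH_{uv}=t. \tag{1}$$

For a set $D$ of pairs and $\eta\in\{0,1\}^D$, write $\mathcal E=\{A_D=\eta\}$. Let $r_v$ count the pairs $e\in D$ at $v$ with $\eta_e=1$. We condition only on events of positive probability.

**Lemma 4.** Let $|D|\le n^{1/2}$ and $uv\notin D$. Put $P=\mathbb P(A_{uv}=1\mid\mathcal E)$ and $\pi=(d-r_u)(d-r_v)/(dn)$.

(a) $P\le(1+o(1))\pi$ and $P=\pi+o(d/n)$.

(b) If $d>n^{0.96}$, then $P=p(1+O(n^{-0.1}))$.

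(c) If $v$ is not a vertex of $D$ and $\varepsilon=(|D|+1)/n$, then $P\le(1+O(\varepsilon))\pi$ and $P=\pi+O(\varepsilon d/n)$.

*Proof.* Let $X$ be the vertex set of $D+uv$. Consider the 4-cycles $uvxy$ of $\mathsf K$ with $x,y\notin X$. Let $Z_1$ count those on which $G$ contains exactly $uv,xy$, and $Z_0$ those on which it contains exactly $vx,yu$. Switching along the cycle gives

$$\mathbb E[Z_1\mid\mathcal E]=\mathbb E[Z_0\mid\mathcal E].\tag{2}$$

*Case $d\le n^{0.96}$.* Here $Z_1=A_{uv}(nd-O(d^2+|X|d))$ and $Z_0\le(d-r_u)(d-r_v)$. This proves the upper bound in (a), even for $|D|\le2n^{1/2}$. In particular $P\le 2d/n$.

When $A_{uv}=0$, there are $(d-r_u)(d-r_v)$ choices of $vx,uy\in G\setminus D$. A choice fails to count in $Z_0$ only if $x\in X$, $y\in X$, $x=y$ or $xy\in G$. By the upper bound, applied repeatedly, the expected number of failures is $O(|X|d^2/n+d^3/n)=o(d^2)$. This proves (a).

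*Case $d>n^{0.96}$.* We first show that

$$\mathbb P(\lambda(G)>n^{0.8})\le e^{-n^{3/2}}.\tag{3}$$

Keep each pair independently with probability $d/(N+1)$. Hoeffding's inequality and a net give $\|A-\mathbb EA\|\le n^{0.8}-1$, except with probability $e^{-cn^{1.6}}$. So it suffices to show that this binomial graph is $d$-regular with probability at least $e^{-O(n\log n)}$.

Its most likely number of edges is $\bar nd/2$, and there are $e^{O(n\log n)}$ degree sequences. Given that number of edges, the constant sequence is the most frequent. Indeed, suppose two vertices (on the same side, if bipartite) have degrees differing by at least 2. Fix everything except how their non-common neighbours are shared between them. By unimodality of binomial coefficients, moving one unit from the larger degree to the smaller does not decrease the number of graphs. This proves (3).

If $\lambda(G)\le n^{0.8}$, then $(A^3)_{uv}=d^3/n+O(dn^{0.8})$. Moreover, always,

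$$Z_1=A_{uv}\big(nd-2d^2+(A^3)_{uv}+O(|X|d)\big),\qquad Z_0=(1-A_{uv})\big(d^2-(A^3)_{uv}+O(|X|d)\big).$$

Hence (2) and (3) give (b) whenever $\mathbb P(\mathcal E)\ge e^{-n}$. Induction on $|D|$ then shows $\mathbb P(\mathcal E)\ge(p/2)^{|D|}\ge e^{-n}$. Part (a) follows because $r_u,r_v=o(d)$.

*Part (c).* The $n-O(|D|+1)$ host neighbours of $u$ outside $D$ are exchangeable. By (a), the expected number of edges from $u$ to them lies between $d-r_u-O(|D|d/n)$ and $d-r_u$. ∎

Let $\chi(r)=d(d-1)\cdots(d-r+1)/(dq)^{r/2}$. Then $\chi(0)=\chi(2)=1$, $\chi(1)=\sqrt{d/q}$ and $\chi(3)=\mathcal A^{-1/2}$. Also $\chi(r)\le1$ for $r\ne1$.

**Lemma 5.** Let $D$ have at most $n^{0.35}$ pairs, rank $\kappa$, and $l$ leaves. Then

$$\mathbb P(A_D=\eta)\le2^{\kappa+1}\prod_v\chi(r_v)\prod_{e\in D}p^{\eta_e}(1-p)^{1-\eta_e},\qquad \mathbb E\prod_{e\in D}NH_e^2\le2^{\kappa+l+2}. \tag{4}$$

If $\kappa=O(1)$, all degrees in $D$ are 2 or 3, and $2s$ vertices have degree 3, then

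$$\mathbb E\prod_{e\in D}NH_e^2=\mathcal A^{-s}+o(1).\tag{5}$$

*Proof.* Expose first a spanning forest of $D$, so that each pair has a new endpoint, and use Lemma 4(c). The accumulated error is $1+O(|D|^2/n)$. Then expose the remaining $\kappa$ pairs, using Lemma 4(a) and $1\le2(1-p)$. The numbers $\pi$ for the pairs with $\eta_e=1$ multiply to $(q/n)^{\sum\eta_e}\prod_v\chi(r_v)$. This gives the first bound. Under the hypotheses of (5), every $\pi$ is at least $d/(9n)$ and equals $p+O(1/n)$. In that case the first bound is an equality with $1+o(1)$ in place of $2^{\kappa+1}$.

Now $pN\alpha^2=1-p$ and $(1-p)N\beta^2=p$. So we must average $\prod_v\chi(r_v)$ over independent $\eta_e$ that *vanish* with probability $p$. Let $Z$ be the number of zeros. The product is at most $(d/q)^{Z+l/2}$, and under the hypotheses of (5) it is $\mathcal A^{-s}e^{O(Z/d)}$. Finally, $\mathbb Ee^{\pm CZ/d}=(1+O(1/n))^{|D|}=1+o(1)$. ∎

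## 3. Pairs traversed once

Fix $D$ and $\mathcal E$ with $|D|\le n^{0.35}$. For a set $S$ of pairs disjoint from $D$, put

$$Y_e=NH_e,\qquad M(S)=\mathbb E\Big[\prod_{e\in S}Y_e\ \Big|\ \mathcal E\Big].$$

A vertex outside $S\cup D$ is *fresh*. Let $j_v,\delta_v$ be the degrees of $v$ in $S$ and $D$. Let $\nu(S)$ be the rank of the multigraph obtained from $S$ by merging all vertices of $D$ into one. Define $\omega(j,\delta)=(j+\delta)!/\delta!$, except that $\omega(2,0)=1$. Set

$$w(S)=5^{\nu(S)}\prod_v\omega(j_v,\delta_v).$$

Interior vertices of paths of $S$ that avoid $D$ cost nothing in $w$.

**Lemma 6.** If $|S|\le n^{0.35}$, then $|M(S)|\le3w(S)$. If $S^+$ is obtained by replacing one pair of $S$ by a path of length 3 through fresh vertices, then $M(S^+)=-M(S)+o(w(S))$, uniformly.

*Proof.* Put $k=\lfloor n^{0.4}\rfloor$. We study all $S$ with $|S|\le k+2$.

*Step 1: removing a leaf.* Suppose $ux\in S$ and $x$ meets no other pair of $S\cup D$. Put $S'=S-ux$ and $h=\sum_{uv\in D}H_{uv}$, which is constant on $\mathcal E$. Let $X$ consist of $u$ and the vertices of $S'\cup D$. Multiply $\sum_vY_{uv}=Nt$ by $\prod_{S'}Y_e$. Using (1) and exchangeability outside $X$, we get

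$$\big(1+O(\tfrac kn)\big)M(S)=\big((2-j_u)t-h\big)M(S')-\sum_{v:\,uv\in S'}M(S'-uv)-\frac1N\sum_{v\in X:\,uv\notin S'\cup D}M(S'+uv).\tag{6}$$

*Step 2: cutting a pair.* Let $uv\in S$ and $S'=S-uv$. Take a 4-cycle $uvxy$ with $x,y$ fresh, and number $uv,vx,xy,yu$ as $1,2,3,4$. We have $A_e=p(1+\alpha Y_e)$ and $1-A_e=(1-p)(1+\beta Y_e)$. Therefore $A_1A_3(1-A_2)(1-A_4)-A_2A_4(1-A_1)(1-A_3)$ is a nonzero multiple of

$$\Theta=Y_1+Y_3-Y_2-Y_4+t(Y_1Y_3-Y_2Y_4)-\tfrac1N\big(Y_1Y_3(Y_2+Y_4)-Y_2Y_4(Y_1+Y_3)\big).$$

By switching, $\Theta$ has mean zero given all other pairs. Multiply by $\prod_{S'}Y_e$, take expectations, and apply (6) to the isolated pair $xy$ in $S'+xy$ and $S+xy$. This gives

$$(1+t^2+o(1))M(S)=-(t+o(1))M(S')+M(S'+vx)+M(S'+uy)+tM(S'+vx+uy)+\mathcal R.\tag{7}$$

Here $\mathcal R$ is a linear combination, with coefficients $O(1/n)$, of the values of $M$ at the following sets:

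* $S+xz$ and $S'+xz$, with $z$ a vertex of $S\cup D$;
* the four sets obtained by adding three pairs of the 4-cycle to $S'$.

All these sets have $\nu\le\nu(S)$.

*Step 3: a crude bound.* We claim

$$|M(S)|\le(Cn^{0.48})^{|S|}.\tag{8}$$

If $d\le n^{0.96}$, expose $S$ one pair at a time. By Lemma 4(a), each $|Y_e|$ has conditional mean at most $2d\alpha+N|\beta|\le C\sqrt d$.

If $d>n^{0.96}$, let $m=\lfloor n^{0.09}\rfloor$. For each $e\in S$ choose $m$ cycles as in Step 2, with all fresh vertices distinct. Call their polynomials $\Theta_{e,i}$. Replacing one factor at a time gives

$$M(S)=\mathbb E\Big[\prod_{e\in S}\frac1m\sum_{i\le m}(Y_e-\Theta_{e,i})\ \Big|\ \mathcal E\Big].$$

By Lemma 4(b), the law of the pairs involved has density at most $(1+Cn^{-0.1})^{(3m+1)|S|}\le2^{|S|}$ with respect to independent Bernoulli($p$) variables. Under the independent law the factors are independent. For fixed $e$, the variables $Y_e-\Theta_{e,i}$ are then orthogonal, with second moment $O(N+t^2N^2)=O(n^{1.04})$. So each factor has $L^2$ norm $O(n^{0.475})$, which proves (8).

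*Step 4: a maximum principle.* Let $\theta=n^{0.49}$ and

$$W_1(S)=(1+n^{-1/2})^{|S|}w(S),\qquad W_2(S)=2^{-k}\theta^{|S|}(5\theta)^{\nu(S)}.$$

For $1\le|S|\le k$, choose an identity $M(S)=\sum_Za_ZM(Z)$ as follows. If $\nu(S)>0$, use (7) at a pair whose removal lowers $\nu$. If $\nu(S)=0$, the merged graph is a forest. Then $S$ has a leaf outside $D$, and we use (6). We claim that

$$\sum_Z|a_Z|\,W_i(Z)/W_i(S)<1\qquad(i=1,2).\tag{9}$$

We use two elementary inequalities. The first is $1\le\omega(j+1,\delta)/\omega(j,\delta)\le2(j+\delta+1)$. The second, for $j\ge1$, is

$$(|j-2|+\delta)\,\omega(j-1,\delta)+(j-1)\,\omega(j-2,\delta)\le\omega(j,\delta),\tag{10}$$

where the second term is absent if $j=1$.

In (7), the four displayed sets have rank $\nu(S)-1$ and size at most $|S|+1$. No old vertex gains degree in them, and new leaves have weight 1. They contribute at most $4/5+o(1)$ to (9), for both $i$. The remainder contributes $O(k^2/n)=o(1)$ for $W_1$, and $O((k\theta+\theta^2)/n)=o(1)$ for $W_2$.

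In (6) with $W_1$, inequality (10) bounds the contribution of the first two terms on the right by $(1+n^{-1/2})^{-1}$. The last term contributes $O(n^{-1}\sum_{v\in X}(j_v+\delta_v+1))=O(k/n)$. Since $k/n=o(n^{-1/2})$, (9) follows. With $W_2$, the total is $O(k/\theta+k\theta/n)=o(1)$.

By (9), the maximum of $|M|/(W_1+W_2)$ over $|S|\le k+2$ is attained at $S=\emptyset$ or at $|S|>k$. There the ratio is at most 1, by (8). For $|S|\le2n^{0.35}$ we have $W_1\le2w$ and $W_2\le1$, so $|M(S)|\le3w(S)$.

*Step 5: the sign change.* Let $S^+$ replace $uv$ by the path $uu_1u_2v$, so that $w(S^+)=w(S)$. Apply (7) to $S$ at $uv$ and to $S^+$ at $u_2v$. By Step 4, both remainders are $o(w(S))$. Up to renaming fresh vertices, each of the four main sets for $S^+$ is the corresponding set for $S$ with a pendant path of length 2 attached. By (6) with $j_u=2$ and $h=0$, attaching this path changes the sign of $M$, up to $o(w(S))$. ∎

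## 4. Tame graphs

A *frame* is a graph $F\subset\mathsf K$ of minimum degree at least 2, with one chosen vertex in each component that is a cycle. Its *nodes* are the $V_2$ chosen vertices and the $V_3$ vertices of degree at least 3. The nodes cut $F$ into $E$ paths, possibly closed, called *threads*.

Write $V=V_2+V_3$, and let $\Delta_v$ be the degree of $v$. Define the *excess* $s=E-V$, and put $\mu=\sum_{\Delta_v\ge3}(\Delta_v-3)$. Then $F$ has $|F|-s$ vertices, and

$$\mu+V_3=2s,\qquad E-V_2=3s-\mu.\tag{11}$$

Let $j_0=\lfloor0.9\log_qn\rfloor$. Call a graph *tame* if, for each $j\le j_0$, any two vertices (possibly equal) are joined by at most $C_0(j+1)^4$ non-backtracking walks of length $j$. Subgraphs of tame graphs are tame, and so are graphs of girth greater than $2j_0$. Constants below may depend on $C_0\geq1$.

**Lemma 7.** For an absolute $C_0$, the graph $G$ is tame with probability at least $1-n^{-1/11}$. If $d\ge n^a$, a suitable $C_0(a,m)$ gives probability at least $1-n^{-m}$.

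*Proof.* Fix $\kappa\ge2$ and let $l=O(\log n)$. A connected graph of rank $\kappa$ contains a connected frame of excess $\kappa-1$, which has at most $3\kappa$ threads. Count such frames and use (4). The probability that $G$ has a connected subgraph of rank $\kappa$ with at most $l$ edges is then at most

$$C_\kappa\, l^{3\kappa}q^ln^{1-\kappa}.\tag{12}$$

Now add the non-backtracking walks of length $j$ from $u$ to $v$ one at a time. After the first, any walk that adds an edge raises the rank of the union, since otherwise it would backtrack at a new leaf. So either the union has rank less than $\kappa$ and at most $\kappa j$ edges, or it contains a connected subgraph of rank $\kappa$ with at most $(\kappa+1)j$ edges.

By (12), outside probability $n^{1.9-0.1\kappa+o(1)}$, every such union with $j\le j_0$ has at most $\kappa j$ edges. If $d\ge n^a$, then $j_0\le1/a$, and the number of walks is at most $(\kappa j+1)^j=O(1)$. Taking $\kappa$ large proves the second claim.

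In general, take $\kappa=30$. Outside a further probability $n^{-0.1+o(1)}$, the graph $G$ has no connected subgraph of rank 2 with at most $j_0$ edges. Each union for a length $i\le j_0/3$ then has at most one cycle. It therefore carries at most two non-backtracking walks of length $i$ between its endpoints. Split a walk of length $j\le j_0$ into at most five pieces, each of length 1 or at most $j_0/3$. This leaves at most $2^5(30j+1)^4$ walks. ∎

**Lemma 8.** Let $F$ be a frame with $E$ threads and $|F|\le n^{0.35}$. Let $U$ be a union of threads, and let $\Gamma\subset U$ be tame with maximum degree at most $d$. Give weight $q^{-1/2}$ to the pairs of $\Gamma$ and $N^{-1/2}$ to those of $U\setminus\Gamma$. Let $R(u,v)$ be the total weight of the non-backtracking walks in $U$ from $u$ to $v$, including the empty walk. Then $\|R\|\le C\log^3(3E)$.

*Proof.* Let the symmetric matrix $A_j$ count non-backtracking walks of length $j$ in $\Gamma$. Let $a_j$ be its largest row sum, so that $\|A_j\|\le a_j$ and $a_{i+j}\le a_ia_j$.

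A walk of length $j$ from a given vertex has at most $2Ej+2$ possible last steps, as one sees from its final stretch after its last departure from a node. Tameness gives $a_j\le CEj^5$ for $1\le j\le j_0+1$. In particular $a_{j_0+1}\le n^{0.36}\le q^{0.4(j_0+1)}$. Hence, for all $j$,

$$q^{-j/2}\|A_j\|\le CE(j+1)^5q^{-j/10}\le CE\,2^{-j/20}.\tag{13}$$

Let $\mathcal D$ be the degree matrix of $\Gamma$, and put $P(h)=I-hA_1+h^2(\mathcal D-I)$. The usual recursion for $A_j$ gives $P(h)\sum_jh^jA_j=(1-h^2)I$. By (13) this holds for $0\le h\le h_1=q^{-1/2}$. Thus $P(h)$ is invertible on this interval, and by continuity it is positive definite. For $0\le\rho<1$,

$$P(\rho h_1)=\rho P(h_1)+(1-\rho)\big(I-\rho h_1^2(\mathcal D-I)\big)\succeq(1-\rho)^2I.$$

Since the $A_j$ have nonnegative entries, $(\rho h_1)^j\|A_j\|\le(1-\rho)^{-2}$. Taking $\rho=j/(j+1)$ gives $q^{-j/2}\|A_j\|\le e(j+1)^2$. Together with (13), this shows that $R_\Gamma=\sum_jq^{-j/2}A_j$ has norm at most $C\log^3(3E)$.

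Finally, let $A_U$ be the adjacency matrix of $U$. Entrywise, $R\le\sum_{i\ge0}R_\Gamma(N^{-1/2}A_UR_\Gamma)^i$, and $\|A_U\|\le n^{0.35}$. Hence $\|R\|\le2\|R_\Gamma\|$. ∎

## 5. Counting walks

A *circuit* is a closed walk $\gamma$ in $\mathsf K$ with a specified start and no backtracking, including at the start. Let $H(\gamma)$ be the product of the $H_e$ along it. For the operator of (E3), $\operatorname{tr}B^j=\sum_{|\gamma|=j}H(\gamma)$. Define two indicators:

* $I(\gamma)=1$ if the edges of $G$ that $\gamma$ traverses at least twice form a tame graph;
* $J(\gamma)=1$ if the set of all pairs that $\gamma$ traverses is a tame graph.

The indicator $J$ is deterministic, and $J\le I$. If $G$ is tame, then $I(\gamma)=1$ for every $\gamma$.

The union of a tuple of circuits $(\gamma_1,\dots,\gamma_r)$ is a frame: in each cycle component, choose the start of the first circuit lying there. Call the tuple *admissible* if $r=2$, or if all $J(\gamma_i)=1$.

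**Proposition 9.** Fix $r$ and let $rL\le n^{0.35}$. Summing over admissible tuples of excess $s$ with all $|\gamma_i|\le L$,

$$L^{-r}\sum\Big|\mathbb E\prod_iH(\gamma_i)I(\gamma_i)\Big|\le C\Big(\frac{CL^3}{n\sqrt{s+1}}\Big)^s.$$

The tuples having a thread of length at most $\delta L$ contribute at most $C_s\,\delta\,(L^3/n)^s$ to the left side.

*Proof.* **One frame.** Fix the frame $F$. Rotate each circuit to start at a node. This costs a factor at most $L^{r-V_2}$, since $V_2$ circuits already start at nodes.

Let $S$ be the union of the threads traversed exactly once in total, and let $D=F\setminus S$. *Mark* the traversal of each thread of $S$. Mark two traversals of each thread of $D$, in different circuits if possible. Give each circuit one more mark, of length zero, at its start. Let $U_i\subset D$ be the union of the threads having an unmarked traversal in $\gamma_i$.

There are at most $C^E$ choices for $S$, the $U_i$, the starting nodes, and the direction and owner of each mark. Fix these choices and condition on $A_D=\eta$. This determines every $I(\gamma_i)$.

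If $I(\gamma_i)=1$, then $U_i\cap G$ is tame. This is clear when $J(\gamma_i)=1$. When $r=2$, a circuit with an unmarked traversal of a thread also has a marked one, so it traverses that thread at least twice. Let $R_i$ be the matrix of Lemma 8 for $U_i$ and $\Gamma=U_i\cap G$.

The circuit $\gamma_i$ is determined by the cyclic order of its marks and by the walks in $U_i$ that join consecutive marks. Therefore the absolute weight of its unmarked traversals, summed over $\gamma_i$, is at most

$$\operatorname{per}\big(R_i(\text{end of }a,\ \text{start of }b)\big)_{a,b},$$

where $a,b$ range over its marks.

We use an inequality of Marcus–Newman type [MN]. If $v$ occurs $x_v$ times among $u_1,\dots,u_m$ and $y_v$ times among $v_1,\dots,v_m$, then

$$\operatorname{per}\big(R(u_a,v_b)\big)_{a,b\le m}\le\|R\|^m\prod_v\sqrt{x_v!\,y_v!}.$$

Indeed, let $\Pi$ be the projection onto symmetric tensors. The permanent equals $m!\langle\Pi e_{\mathbf u},R^{\otimes m}\Pi e_{\mathbf v}\rangle$, and $\|\Pi e_{\mathbf u}\|^2=\prod_vx_v!/m!$.

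There are at most $2E+r$ marks, and at most $j_v+2\delta_v+2r$ of their endpoints lie at the node $v$. So the unmarked traversals contribute at most

$$C^E(\log3E)^{6E}\prod_{\text{nodes}}\Delta_v^{j_v/2+\delta_v}.$$

By Lemma 6, the conditional mean of $\prod_SH_e$ has absolute value at most $C^EN^{-|S|}\prod_{\text{nodes}}\Delta_v^{j_v}$. Both bounds are uniform in $\eta$. By (4), averaging the remaining factor $\prod_DH_e^2$ over $\eta$ gives at most $C^EN^{-|D|}$. After division by $L^r$, the frame contributes at most

$$C^E(\log3E)^{6E}L^{-V_2}N^{-|F|}\prod_{\text{nodes}}\Delta_v^{3\Delta_v/2}.\tag{14}$$

**Summing over frames.** Order the nodes, and order and orient the threads. This counts each frame $V!\,E!\,2^E$ times. Given the degrees $\Delta_v$, there are at most:

* $(2E)!/\prod_v\Delta_v!$ choices of thread endpoints;
* $(rL)^E/E!$ choices of thread lengths;
* $2^rn^{|F|-s}$ embeddings in $\mathsf K$.

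Since $(n/N)^{|F|}\le2$, the sum of (14) for a given degree sequence is at most

$$C^E(\log3E)^{6E}\,n^{-s}L^{E-V_2}\frac1{V!}\prod_{\text{nodes}}\Delta_v^{\Delta_v/2}.$$

We have $\prod\Delta_v^{\Delta_v/2}\le C^EE^{\mu/2}$, $1/V!\le e^EE^{-V_3}$ and $L\ge E/r$. By (11), the last display is at most

$$C^E(\log3E)^{6E}(L^3/n)^sE^{-\mu/2-V_3}\le C^E(\log3E)^{6E}(L^3/n)^sE^{-s}.$$

Here $s+1\le E\le3s+r$, and there are at most $C^{s+1}$ degree sequences. This proves the first claim. For the second, replace the number of choices of lengths by $E\,\delta L\,(rL)^{E-1}$. ∎

For comparison we also use the *sign model*. Here $\mathsf K=K_n$, the $H_e$ are independent and uniform on $\pm N^{-1/2}$, and the $\xi_i$ are all the eigenvalues of $H$. We set $\mathcal A=1$ and $I=J=1$. Proposition 9 holds with the same proof: $M(S)=0$ for $S\ne\emptyset$, $NH_e^2=1$, and Lemma 8 applies with $\Gamma=\emptyset$.

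## 6. Limiting moments

Let $\phi_1,\dots,\phi_r$ be continuous and supported in $[-b,b]$, and put $L=bK$. Let $\varsigma_i\in\{\pm1\}$, with all $\varsigma_i=1$ in the bipartite model. Take deterministic coefficients $c_j^{(i)}=\varsigma_i^jK^{-1}(\phi_i(j/K)+o(1))$, uniformly in $j\le L$. Set

$$T_i=\sum_{|\gamma|\le L}c^{(i)}_{|\gamma|}H(\gamma)I(\gamma),\qquad T_i'=\sum_{|\gamma|\le L}c^{(i)}_{|\gamma|}H(\gamma)J(\gamma).$$

**Proposition 10.** We have $\mathbb E(T_i-T_i')^2\to0$ and

$$\mathbb E\prod_iT_i'\to\mathfrak m(\phi_i:\varsigma_i=1)\;\mathfrak m(\phi_i:\varsigma_i=-1).$$

The functional $\mathfrak m$ is the same for all three models and all sequences $d(n)$, and $\mathfrak m(\emptyset)=1$.

*Proof.* Expand both expectations into sums over tuples, all of which are admissible. By Proposition 9, up to an arbitrarily small error uniform in $n$, we may keep only tuples with $s\le s_0$ and all threads longer than $\delta L$. Their frames have girth greater than $2j_0$, so $I=J=1$. This proves the first claim.

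For the second, rotate each $\gamma_i$ back to the beginning of the thread $e_i$ containing its first step. Replace every thread by one edge, keeping both orientations of loops. The resulting multigraph with its $r$ closed walks, up to isomorphism, is the *pattern* of the tuple. Only finitely many patterns remain. They have no nontrivial automorphisms, because the walks cover every edge.

Let $\mathcal O$ be the set of the $r-V_2$ indices of circuits that are not first on a cycle component. A tuple is specified uniquely by its pattern, its thread lengths $\boldsymbol\ell=(\ell_e)$, one of $\ell_{e_i}$ starting points for each $i\in\mathcal O$, and an embedding in $\mathsf K$. If $\gamma_i$ traverses $e$ exactly $m_{ie}$ times, then $|\gamma_i|=\sum_em_{ie}\ell_e$.

There are $(1+o(1))\operatorname{col}(\boldsymbol\ell)\,n^{|F|-s}$ embeddings. Here $\operatorname{col}=1$ for $K_n$, while for $K_{n,n}$ it counts the proper 2-colourings of $F$. It depends only on the parities of the $\ell_e$. Its average over parities is $(n/\bar n)^s$, since each of the $2^V$ colourings of the nodes fits exactly one of the $2^E$ parity vectors.

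Put $Q(\boldsymbol\ell)=N^{|F|}\,\mathbb E\prod_iH(\gamma_i)$. By Lemmas 5 and 6, $Q=O(1)$. Up to $o(1)$, the pattern contributes

$$n^{-s}K^{-r}\sum_{\boldsymbol\ell}\operatorname{col}(\boldsymbol\ell)\,Q(\boldsymbol\ell)\prod_{i\in\mathcal O}\ell_{e_i}\prod_i\varsigma_i^{|\gamma_i|}\phi_i(|\gamma_i|/K).\tag{15}$$

By (11), the sum of absolute values in (15) is $O(K^{-\mu})$. It follows that (15) tends to zero in each of the following cases, taken in order.

1. *A node has degree at least 4.* Then $\mu\ge1$.
2. *A thread is traversed at least three times.* Then $Q=O(2^{-\delta L/2})$, since $|H_e|\le2^{-1/2}$.
3. *A thread $e$ is traversed once.* By Lemma 6, replacing $\ell_e$ by $\ell_e+2$ changes $Q$ to $-Q+o(1)$. This preserves all parities, and the other factors are continuous in $\boldsymbol\ell/K$. So the terms cancel in pairs.
4. *A thread $e$ is shared by circuits of opposite signs.* Now every thread is traversed twice, so $Q=\mathcal A^{-s}+o(1)$ by (5). Also $\operatorname{col}=1$, and the factor $(-1)^{\ell_e}$ causes cancellation.

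In each remaining pattern, again $Q=\mathcal A^{-s}+o(1)$, and the product of the signs is 1. Since $K^3=\mathcal A\bar n$, (15) is a Riemann sum. Letting $n\to\infty$ and then $\delta\to0$, it converges to

$$\int_{(0,\infty)^E}\prod_{i\in\mathcal O}x_{e_i}\prod_i\phi_i\Big(\sum_em_{ie}x_e\Big)\,dx.\tag{16}$$

Define $\mathfrak m(\phi_1,\dots,\phi_r)$ as the sum of (16) over all patterns with $\mu=0$ and every thread traversed twice. There are finitely many for each $s$. The sum converges absolutely, by Proposition 9 and the same computation with $|\phi_i|$.

At a node of degree 3 in such a pattern, every two of the three half-edges are joined by a passage of some circuit, because circuits do not backtrack. So, outside case 4, all circuits in one component have the same sign. The surviving patterns are exactly the disjoint unions of a pattern for the positive indices and one for the negative indices. This gives the product formula. ∎

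## 7. From walks to eigenvalues

**Proposition 11.** Let $n^{1/3}\le\Lambda\le n^{0.35}$ and $\varsigma=\pm1$. Let $\phi$ be even, supported in $[-b,b]$, and of bounded $C^3$ norm; it may depend on $n$. Define the polynomial $f$ by

$$f(z+z^{-1})=\sum_{k\in\mathbb Z}f_kz^k,\qquad f_k=\varsigma^k\Lambda^{-1}\phi(k/\Lambda).\tag{17}$$

In all three models there are deterministic $c_j=f_j+o(1/\Lambda)$ such that, with $L=b\Lambda$ and a deterministic error,

$$\sum_if(\xi_i)=\sum_{1\le j\le L}c_j\operatorname{tr}B^j-2(K/\Lambda)^3\phi''(0)+o(1).$$

*Proof.* **The determinant.** In the graph models, the matrix $\mathcal M(z)$ of (E3) is a linear combination of the identity, $A$, and the adjacency matrix of $\mathsf K\setminus G$. On a nontrivial eigenvector with eigenvalue $\lambda_i$, the last matrix acts as $-\iota-\lambda_i$. Substitution gives the corresponding eigenvalue of $\mathcal M(z)$:

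$$\frac{z(1-z^2/N)(\zeta(z)-\xi_i)}{(1-\alpha^2z^2)(1-\beta^2z^2)},\qquad \zeta(z)=z+z^{-1}+\epsilon(z),\qquad\epsilon(z)=\frac{\iota tz^2}{N-z^2}.$$

The constant vector has eigenvalue $(1+z^2)/((1+\alpha z)(1+\beta z))$. In the bipartite model, the other trivial vector has the same eigenvalue with $z$ replaced by $-z$.

Hence $\det(1-zB)=\Omega(z)\prod_i(\zeta(z)-\xi_i)$ with $\Omega$ deterministic, and

$$\frac{z\Omega'(z)}{\Omega(z)}=\bar n\,g(z)+(2-\iota)\frac{2z^2}{1+z^2}+h(z),\tag{18}$$

$$g(z)=1-\frac{(q-1)\alpha^2z^2}{1-\alpha^2z^2}-\frac{(q'-1)\beta^2z^2}{1-\beta^2z^2}.$$

Both $g$ and $h$ are analytic and uniformly bounded on $|z|\le1.2$.

The identity $Nq-q'=(q-1)(N+1)+2$, and the same with $q,q'$ exchanged, give $g(1)=O(1/n)$. Moving a constant into $h$, we may assume $g(1)=0$. Write $g=\sum_jg_jz^j$. Then

$$\sum_jj^2g_j=-4\left[\frac{(q-1)\alpha^2(1+\alpha^2)}{(1-\alpha^2)^3}+\frac{(q'-1)\beta^2(1+\beta^2)}{(1-\beta^2)^3}\right]=-4\mathcal A+o(1).\tag{19}$$

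Indeed, the bracket tends to $q(q+1)/(q-1)^2$ if $q$ is fixed, and to 1 if $q\to\infty$.

In the sign model, (E3) gives $\epsilon=0$ and $\Omega=z^n(1-z^2/N)^{n(n-3)/2}$. Only the first term of (18) is then present, with $g=1-(N-1)z^2/(N-z^2)$. Again $g(1)=0$ and $\sum_jj^2g_j=-4+o(1)$.

**Extracting coefficients.** The function $\zeta'\,(f(\zeta)-f(\xi))/(\zeta-\xi)$ is the derivative of a polynomial in $\zeta$, so it has no residue at $0$. Thus $f(\xi)=[z^0]\,f(\zeta)\,(-z\zeta')/(\zeta-\xi)$. Taking the logarithmic derivative of the determinant gives

$$\sum_if(\xi_i)=[z^0]\;f(\zeta(z))\Big(\sum_{j\ge1}z^j\operatorname{tr}B^j+\frac{z\Omega'(z)}{\Omega(z)}\Big).$$

Put $c_j=[z^{-j}]f(\zeta(z))$, which vanishes for $j>L$. Write $f^{(m)}(z+z^{-1})=\sum_kf_k^{(m)}z^k$. Differentiation gives

$$f^{(m+1)}_{k-1}-f^{(m+1)}_{k+1}=kf_k^{(m)}.\tag{20}$$

Hence $|f_k^{(m)}|\le CL^{2m}/\Lambda$. Taylor expansion in $\epsilon=O(1/n)$ yields $c_j=f_j+O(L^2/(n\Lambda))$, as claimed.

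In (18), the term $h$ contributes $O(1/\Lambda)$. The middle term contributes a bounded multiple of $\sum_{j\ge1}(-1)^jc_{2j}=o(1)$.

For $\bar ng$, consider each order $m$ of the Taylor expansion. The function $g\epsilon^m$ is even and vanishes at 1, so we may replace $f_j^{(m)}$ by $f_j^{(m)}-f_0^{(m)}$. For $m\ge1$ and even $j$, (20) bounds this difference by $Cj^2L^{2m-2}/\Lambda$. The $j$-th coefficient of $g\epsilon^m$ is at most $C(C/n)^m1.2^{-j}$ in absolute value. So the orders $m\ge1$ contribute $O(1/\Lambda)$ in total. By (19), order zero contributes

$$\frac{\bar n}\Lambda\sum_jg_j\big(\phi(j/\Lambda)-\phi(0)\big)=-2(K/\Lambda)^3\phi''(0)+o(1).\qquad∎$$

## 8. Proofs of the main results

Polynomials of the form (17), with a given $\varsigma$ and $\Lambda$, are closed under products. The function $\phi$ of a product is the discrete convolution $\Lambda^{-1}\sum_j\phi_1(j/\Lambda)\phi_2(\cdot-j/\Lambda)$. They are also closed under multiplication by $\Lambda^2(\varsigma\xi-2)$, which replaces $\phi$ by its second difference quotient.

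### Proof of Theorem 2

Fix an even $\psi\in C_c^\infty$ that is nonnegative, and positive on $[-1,1]$. Let $\Lambda=\tau n^{1/3}$ with $1\le\tau\le n^{0.01}$. Let $f_\psi$ be the polynomial (17) for $\psi$.

If $G$ is tame, Proposition 11 gives $\sum_if_\psi(\xi_i)^2=T+O(1)$, where $T=\sum_\gamma c_{|\gamma|}H(\gamma)I(\gamma)$. Proposition 9 with $r=2$ gives

$$\mathbb ET^2\le C\sum_s\big(C\tau^3/\sqrt{s+1}\big)^s\le Ce^{C\tau^6}.$$

If some $\varsigma\xi_i>2+xn^{-2/3}$, then $\varsigma\xi_i=2\cosh y$ with $y\ge\frac12\sqrt x\,n^{-1/3}$. The terms $\Lambda/2\le k\le\Lambda$ of (17) then give $f_\psi(\xi_i)\ge ce^{\tau\sqrt x/4}$. By Markov's inequality, the probability that this happens and $G$ is tame is at most $C\exp(C\tau^6-\tau\sqrt x)$.

Take $\tau=c_1x^{1/10}$ with $c_1$ small. Bounded $x$ is covered by increasing $C$. Sum over both signs and apply Lemma 7. ∎

### Proof of Theorem 1

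Take $\Lambda=K$. A *test sequence* is a sequence of polynomials (17) whose functions $\phi_n$ are even and smooth, have a common compact support, and converge with all derivatives to some $\phi$. The two operations above preserve test sequences. Such an $f$ is uniformly bounded on $|\xi|\le2+R/K^2$ for each fixed $R$. Locally uniformly in $x$,

$$f\big(\varsigma(2+x/K^2)\big)\to\Phi(x)=\int\phi(y)\cosh(y\sqrt x)\,dy.$$

Write $\mathcal L(f)=\sum_if(\xi_i)$. By Lemma 7 and Propositions 10 and 11,

$$\mathcal L(f)=T'-2\phi''(0)+o_{\mathbb P}(1),\tag{21}$$

where all mixed moments of the variables $T'$ converge. In particular $\mathcal L(f)$ is tight. The argument below applies to all three models. In the bipartite model we use only $\varsigma=1$ and the symmetry of the spectrum.

*Tightness.* Take a nonzero, even, nonnegative $\psi\in C_c^\infty$, with polynomial $f_\psi$ and transform $\Psi$. The function $f_\psi(\varsigma\xi)$ increases for $\xi\ge2$, and $\Psi(x)\to\infty$ as $x\to\infty$. Tightness of $\mathcal L(f_\psi^2)$ therefore shows that the top point of $\Xi_n^\varsigma$ is bounded above in probability.

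Given $R$, we have $\Psi>0$ on $[-R,\infty)$ if $\psi$ has small enough support. So $\Xi_n^\varsigma[-R,\infty)$ is tight as well. Pass to a subsequence along which the processes converge jointly, to limits $\Xi^\pm$ whose supports are bounded above.

*Moments of the limit.* Fatou's lemma gives $\Xi^\varsigma(\Psi^2)<\infty$ almost surely. Let $f$ be a test sequence of sign $\varsigma$. The eigenvalues with $K^2|\varsigma\xi_i-2|>R$ contribute to $\mathcal L(f_\psi^2f)$ at most

$$R^{-2}\max_i|f(\xi_i)|\;\mathcal L\big(K^4(\varsigma\xi-2)^2f_\psi^2\big)$$

in absolute value. This is $R^{-2}$ times a tight variable. Hence $\mathcal L(f_\psi^2f)\to\Xi^\varsigma(\Psi^2\Phi)$ in law, jointly over finitely many test sequences.

By (21) and uniform integrability, the mixed moments of these limits are the limits of the mixed moments of $T'-2\phi''(0)$ for the sequences $f_\psi^2f$. By Proposition 10, they factor over the two signs and do not depend on the model. In the sign model, $\Xi^+$ is the $\mathrm{Airy}_1$ process by (E1). So the mixed moments of the variables $\Xi^\pm(\Psi^2\Phi)$ are those of independent $\mathrm{Airy}_1$ processes, or of one such process in the bipartite model.

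*Identification.* For $u>0$, the Gaussian $(4\pi u)^{-1/2}e^{-y^2/(4u)}$ has transform $e^{ux}$. Smooth even cutoffs of it give transforms $\Phi_R\to e^{ux}$ pointwise, with $|\Phi_R|\le1+e^{ux}$. By dominated convergence, $\Xi^\pm(\Psi^2\Phi_R)\to\Xi^\pm(\Psi^2e^{ux})$ almost surely.

The function $\Psi$ decays faster than every power at $-\infty$, and is $O(e^{C\sqrt x})$ at $+\infty$. By (E2), every moment of the Airy statistic of $\Psi^2\Phi_R$ is bounded uniformly in $R$. The same then holds for $\Xi^\pm$, so the equality of mixed moments passes to the limit.

Thus the joint moment measures of $\Psi^2\Xi^\pm$ have the same finite Laplace transforms, at all positive arguments, as their Airy counterparts. These measures therefore coincide. Since $\Psi$ can be chosen positive on any given half-line $[-R,\infty)$, the joint moment measures of $\Xi^\pm$ are the Airy ones. By (E2), they determine the law. Every subsequential limit is the claimed one. ∎

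### Proof of Corollary 3

Here we allow every $d$ with $d_*\ge3$. The inequality $\lambda(G)\le2\sqrt{d-1}$ says that $\Xi_n^\pm$ has no point above

$$x_n^\pm=K^2\Big(\frac{2\sqrt{d-1}\pm\iota p}{\sigma}-2\Big),\qquad\text{where}\quad \frac{\sqrt{d-1}}\sigma=\sqrt{\frac{1-1/N}{1-p}}.$$

Pass to a subsequence on which $dn^{-1/3}\to\vartheta\in[0,\infty]$.

If $\vartheta<\infty$, then $x_n^\pm=K^2p+o(1)\to(\bar n/n)^{2/3}\vartheta$. Here we use that $\mathcal A$ is bounded, and that $\mathcal A\to1$ when $\vartheta>0$.

If $\vartheta=\infty$, then $x_n^\pm\ge K^2p/2\to\infty$.

In both cases Theorem 1 gives the stated probability. ∎
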